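\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\g{\gamma}
\def\tg{\tilde g}
\def\tO{\tilde\Omega}
\def\cH{\mathcal H}
\def\cG{\mathcal G}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Local scattering rigidity for magnetic systems in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that near a strictly magnetic convex boundary point, the scattering relation determines a smooth metric and a magnetic field up to a diffeomorphism fixing the boundary. The dimension is any $n\ge2$, no conformal class is prescribed, and travel times are not used. For zero magnetic field this gives local boundary rigidity of smooth surfaces. We also prove local injectivity of the ray transform on surfaces, and global rigidity under a convex foliation condition.
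\end{abstract}
\maketitle

\section{Introduction and main results}

A \emph{magnetic system} $(M,g,\Omega)$ consists of a smooth Riemannian manifold with boundary and a closed $2$-form. Its \emph{magnetic geodesics} are the unit speed solutions of
$$\nabla_{\dot\g}\dot\g=Y\dot\g,\qquad \langle Yv,w\rangle_g=\Omega(v,w).$$
They define a flow on the unit sphere bundle $SM$, with generator $G$. Let $r$ be a boundary defining function, positive in the interior. The boundary is \emph{strictly magnetic convex} at $p$ if $(r\circ\g)''(0)<0$ for every magnetic geodesic tangent to $\p M$ at $\g(0)=p$.

Let $\p_+SM$ and $\p_-SM$ be the inward and outward unit vectors at the boundary. The \emph{scattering relation} $L$ sends a vector in $\p_+SM$ to the exit vector of its magnetic geodesic, and $\ell$ denotes the travel time. Let $\iota:\p M\to M$ be the inclusion. When $\iota^*g=\iota^*\tg$, we compare the scattering relations of two systems by identifying vectors of $\p_\pm SM$ with their tangential projections. A diffeomorphism fixing $\p M$ does not change these data. We prove that, locally, this is the only obstruction to uniqueness.

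\begin{Theorem}\label{local}
Let $n=\dim M\ge2$, and let $\p M$ be strictly magnetic convex at $p$ for both $(g,\Omega)$ and $(\tg,\tO)$. Suppose that $\iota^*g=\iota^*\tg$ near $p$ and $L=\tilde L$ near $S_p\p M$. Then there is a diffeomorphism $\psi$ between neighborhoods of $p$ in $M$, equal to the identity on $\p M$, such that $\psi^*\tg=g$ and $\psi^*\tO=\Omega$.
\end{Theorem}

Zhou \cite{Zh1} proved this when $n\ge3$, the metrics are conformal, and also $\ell=\tilde\ell$ and $\iota^*\Omega=\iota^*\tO$. Theorem \ref{local} removes all four restrictions. In the conformal case $\psi$ is the identity, see Remark \ref{conformal}. For $\Omega=\tO=0$ and $n\ge3$ the theorem is due to Stefanov, Uhlmann and Vasy, first in a conformal class \cite{SUV16} and then in general \cite{SUV21}. The corresponding linear problems for $n\ge3$ were solved in \cite{UV,SUV18,Zh2}. With full data, rigidity is known for simple surfaces \cite{PU,DPSU}, for several classes of simple magnetic systems in higher dimensions \cite{DPSU}, and in the analytic category \cite{HV}. To our knowledge, Theorem \ref{local} is new for $n=2$ even without a magnetic field.

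Write $\Omega=d\alpha$ near $p$. For boundary points $y,y'$ near $p$, the \emph{boundary action} $\mathbb A(y,y')$ is the integral of $|\dot\g|_g-\alpha(\dot\g)$ over the short magnetic geodesic from $y$ to $y'$. For $\alpha=0$ it is the boundary distance. The next statement improves \cite[Theorem 1.3]{Zh1} in the same way.

\begin{Corollary}\label{action}
Let $n\ge2$ and let $\p M$ be strictly magnetic convex at $p$ for both systems. If $\mathbb A=\tilde{\mathbb A}$ near $(p,p)$, the conclusion of Theorem \ref{local} holds.
\end{Corollary}

On surfaces the microlocal method of \cite{UV} is not available. As far as we know, local injectivity of the ray transform has required analyticity or other special structure; see the survey \cite{JR}. Boman's example \cite{Bo} shows that injectivity can fail for smooth positive weights. Our proof also settles this linear question.

\begin{Theorem}\label{linear}
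Let $n=2$ and let $\p M$ be strictly magnetic convex at $p$. If $f\in C^\infty(M)$ integrates to zero over all short magnetic geodesics joining boundary points near $p$, then $f=0$ near $p$.
\end{Theorem}

The local theorem has a global consequence under the foliation condition of \cite{Zh1}.

\begin{Theorem}\label{global}
Let $(M,g,\Omega)$ and $(\tilde M,\tg,\tO)$ be compact connected magnetic systems of dimension $n\ge2$ with the same nonempty boundary, strictly magnetic convex for both. Suppose that $\iota^*g=\iota^*\tg$ and $L=\tilde L$. Assume that there are $f\in C^\infty(M)$ and $a\in\R$ such that $Z=\{f\le a\}$ has empty interior, and that on $M\setminus Z$ we have $df\ne0$ and
$$(f\circ\g)'=0\ \Longrightarrow\ (f\circ\g)''>0$$
along magnetic geodesics. Assume one of the following:
\begin{itemize}
\item[(i)] $Z$ has zero $(n-1)$-dimensional Hausdorff measure, for instance $Z$ is empty or a point;
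\item[(ii)] $\ell=\tilde\ell$.
\end{itemize}
Then there is a diffeomorphism $\psi:M\to\tilde M$ fixing the boundary with $\psi^*\tg=g$ and $\psi^*\tO=\Omega$.
\end{Theorem}

We do not know whether (ii) can be dropped when (i) fails.

For $n\ge3$ we avoid the pseudo-linearization used in \cite{SUV16,SUV21,Zh1}. We use the true linearization, whose quadratic remainder is controlled by interpolation as in \cite{SU,DPSU}. The linear estimate has the exponential weights of \cite{UV} and is proved in Vasy's semiclassical calculus \cite{Va}, with an ellipticity argument modulo gauge in the spirit of \cite{SUV18,Zh2}. It loses derivatives and powers of the large parameter. The new point is that an iteration in this parameter absorbs such losses.

For $n=2$ we use first integrals that are holomorphic in the fibers. They go back to Pestov and Uhlmann \cite{PU}, as does their use to find the conformal class. Holomorphic integrating factors come from \cite{SaU,PSU,Ai}. We were guided by the twistor picture of \cite{BP,BMP}, and by the Cauchy kernels used for the attenuated Radon transform \cite{BS}. The new ingredients are first integrals vanishing on the geodesics through a given point, and an argument in the style of Runge's theorem which moves this point into $M$.

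Section 2 contains the reductions to linear problems. These are solved in Section 3 for $n\ge3$ and in Section 4 for $n=2$. The results above are proved in Section 5.

\section{Reduction to linear problems}

We extend the systems across $\p M$ and work in a small coordinate neighborhood of $p$, where $M=\{r\ge0\}$. By strict convexity there is $c>0$ such that along magnetic geodesics
\begin{equation}\label{convex}
|(r\circ\g)'|\le c\ \Longrightarrow\ (r\circ\g)''\le-c.
\end{equation}
In particular $r\circ\g$ has no local minimum.

Choose $\alpha$ with $d\alpha=\Omega$ and $\alpha(p)=0$. Near $p$, the function $R(v)=|v|_g-\alpha(v)$ is a Finsler metric whose geodesics are the reparametrized magnetic geodesics. We call the $R$-length of a curve its \emph{action}. Two distinct nearby points are joined by a unique short magnetic geodesic, which minimizes the action and depends smoothly on its ends. If the ends $y,y'$ lie on $\p M$, then by \eqref{convex} it runs through the interior of $M$ and is transversal to $\p M$. We call it a \emph{chord}. If $v,v'$ are its end velocities, the first variation formula reads
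\begin{equation}\label{variation}
d\mathbb A=\iota^*(v'^\flat-\alpha)_{y'}-\iota^*(v^\flat-\alpha)_y .
\end{equation}

In this section we assume the hypotheses of Theorem \ref{local}. The first lemma follows \cite{LSU,DPSU}.

\begin{Lemma}\label{jets}
After pulling back the second system by a diffeomorphism fixing $\p M$, the potentials and extensions can be chosen so that $g=\tg$ and $\alpha=\tilde\alpha$ outside $M$, and $\mathbb A=\tilde{\mathbb A}$ near $(p,p)$.
\end{Lemma}

\begin{proof}
Since $L=\tilde L$, the chords $\g,\tilde\g$ from $y$ to $y'$ have the same tangential velocities at their ends. By \eqref{variation}, $d(\tilde{\mathbb A}-\mathbb A)=\beta_y-\beta_{y'}$, where $\beta=\iota^*(\tilde\alpha-\alpha)$. As $y,y'$ are independent variables, applying $d$ gives $d\beta=0$. We may therefore change $\tilde\alpha$ by an exact form so that $\beta=0$. Then $\tilde{\mathbb A}-\mathbb A$ is locally constant off the diagonal and tends to zero at it, so it vanishes.

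Identify the boundary normal coordinates $(r,y)$ of the two metrics. Subtract differentials of functions vanishing on $\p M$, so that $\alpha(\p_r)=\tilde\alpha(\p_r)=0$. Suppose that for some $k\ge1$
$$\tg-g=r^kf_k+O(r^{k+1}),\qquad \tilde\alpha-\alpha=r^k\beta_k+O(r^{k+1}),$$
where $f_k,\beta_k$ are tangential. This holds for $k=1$. Minimality and $\mathbb A=\tilde{\mathbb A}$ give
$$\int_\g(\tilde R-R)\ \ge\ 0\ \ge\ \int_{\tilde\g}(\tilde R-R).$$
Let $y'\to y$ in the unit direction $\omega$. On both chords the integrand is $r^k\big(\frac12f_k(\omega,\omega)-\beta_k(\omega)+o(1)\big)$. Hence $\frac12f_k(\omega,\omega)=\beta_k(\omega)$. Using $\pm\omega$ we get $f_k=0$ and $\beta_k=0$. By induction all jets agree on the boundary, and we can use the same extension for both systems.
\end{proof}

From now on the systems are normalized as in Lemma \ref{jets}. They then have the following \emph{replacement property}: if a magnetic geodesic of one system crosses $M$ along a chord, then replacing this chord by the chord of the other system gives a magnetic geodesic of the other system, with the same action.

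Put
\begin{equation}\label{defF}
F(z,v)=\tfrac12(\tg-g)_z(v,v)-(\tilde\alpha-\alpha)_z(v).
\end{equation}
We write $|F|$ and $|\nabla F|$ for the norms of its coefficients and of their first derivatives.

\begin{Lemma}\label{quadratic}
Let $\g$ be a magnetic geodesic segment of the first system near $p$, with both ends outside $M$, which meets $M$ at most in a point or a chord. Then
$$\Big|\int F(\g,\dot\g)\,dt\Big|\le C\sup_\g\,(|F|+|\nabla F|)^2 .$$
\end{Lemma}

\begin{proof}
Let $\epsilon=\sup_\g(|F|+|\nabla F|)$, which we may assume small. Let $\tilde\g$ be obtained by replacement. Parametrize $\g$ by $R$-length and $\tilde\g$ by $\tilde R$-length. The two curves are then defined on the same interval and have the same initial data and end point. The two geodesic equations differ by $O(\epsilon)$ along $\g$, so Gronwall's inequality gives $\|\g-\tilde\g\|_{C^1}=O(\epsilon)$. Since $\tilde\g$ is a critical point of the $\tilde R$-length with fixed ends,
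$$\int_\g(\tilde R-R)=\int_\g\tilde R-\int_{\tilde\g}\tilde R=O(\epsilon^2).$$
Finally, $\tilde R-R=F+O(\epsilon^2)$ on the $g$-unit tangent vectors of $\g$.
\end{proof}

For $n=2$ we use a different consequence of the replacement property.

\begin{Lemma}\label{transfer}
Let $O$ be a small disc around $p$. There are a neighborhood $O'$ of $p$ and a smooth map $\kappa$, from the $\tg$-unit vectors over $O'$ to the space of orbits of the first system over $O$, with the following properties. It is locally constant along orbits of the second system, and $\kappa(v)$ is the orbit of $v$ when $v$ is based outside $M$.
\end{Lemma}

\begin{proof}
Fix a small $T>0$ and let $\tilde\phi_t$ be the second flow. By \eqref{convex}, if $v\in S_pM$ and $dr(v)\le0$, then $\tilde\phi_t v$ is based outside $M$ for $0<t\le T$. So for $v$ in a small neighborhood $V_+$ of this set of vectors, the segment over $[0,T]$ ends outside $M$ and meets $M$ only close to $p$. Let $\kappa(v)$ be the orbit of the first system through $\tilde\phi_Tv$. Define $\kappa$ in the same way, with $\tilde\phi_{-T}$, on a neighborhood $V_-$ of $\{v\in S_pM:dr(v)\ge0\}$. By the replacement property, the definitions agree on $V_+\cap V_-$ and give the orbit of $v$ outside $M$.
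\end{proof}

Thus each smooth first integral $w$ of the first system gives a first integral $\tilde w=w\circ\kappa$ of the second, with $\tilde w=w$ outside $M$.

\section{A weighted estimate for the ray transform, $n\ge3$}

In boundary normal coordinates, the hypersurface $H=\{r=-\epsilon|y|^2\}$ is strictly magnetic convex at $p$ if $\epsilon>0$ is small. In this section $z=(x,y)$ denotes normal coordinates relative to $H$, centered at $p$, with $g$ Euclidean at the origin and $x\le0$ on $M$. Note that $M\cap\{x=0\}=\{p\}$.

Take an orthonormal frame $e_1,\dots,e_{n-1}$ of the level sets of $x$, with $e_j=\p_{y_j}$ at the origin. Write vectors as $\lambda\p_x+w\cdot e$. For $\omega\in S^{n-2}$, let $\g_{z,\lambda,\omega}(t)=(x(t),y(t))$ be the magnetic geodesic from $z$ with initial velocity $\lambda\p_x+\sqrt{1-\lambda^2}\,\omega\cdot e$. We denote the components of its velocity by $\lambda(t),w(t)$. By convexity, for small $T$, $|z|$, $|\lambda|$ and $|t|\le T$,
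\begin{equation}\label{parabola}
x(t)\ge x+\lambda t+ct^2\ge x-C\lambda^2 .
\end{equation}

Let $\mathcal P$ be the polynomials in $w$ of degree at most one. Let $\mathcal Q$ be those of degree at most two without constant term. An element of $\mathcal Q$ vanishing on $S^{n-2}$ is zero. For a $\mathcal Q$-valued function $F$, set
$$IF(z,\lambda,\omega)=\int_{-T}^TF_{\g_{z,\lambda,\omega}(t)}(w(t))\,dt .$$

\begin{Proposition}\label{carleman}
Let $T$ be small, let $B$ be a ball around $0$ which is small depending on $T$, and let $B_0\Subset B$ be a smaller ball. There are $k$ and $C$ such that for all $F\in C_c^\infty(B_0;\mathcal Q)$ and all large $\tau$,
$$\sup e^{\tau x}|F|\le C\tau^k\sup e^{\tau x}|\p_z^\nu IF(z,\lambda,\omega)|,$$
where the last supremum is over $z\in B$, $|\lambda|\le\tau^{-1/2}$, $\omega\in S^{n-2}$ and $|\nu|\le k$.
\end{Proposition}

\subsection{Two operators and their symbols}
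Put $h=\tau^{-1/2}$. We use the classes $\Psi^m$ of \cite[Section 2]{Va}, where the parameter is our $h^2$. Symbols satisfy $|\p_z^\nu\p_\zeta^{\nu'}a|\le C\langle\zeta\rangle^{m-|\nu'|}$ uniformly in $h$, and $\zeta=(\xi,\eta)$ is quantized as $(-ih^2\p_x,-ih\p_y)$. In the variables $(x/h^2,y/h)$ these are ordinary pseudodifferential operators, and each space derivative of a symbol gains a factor $h$. We write $\|\cdot\|_s$ for the Sobolev norms in these variables. Composition, boundedness, pseudolocality and the elliptic parametrix construction hold as usual. The remainders are \emph{negligible}, that is, $O(h^\infty)$ between any two Sobolev spaces.

We regard $U=(U_1,U_0)\in\C\oplus\mathcal P$ and $F=(F_2,F_1,F_0)\in\C\oplus\mathcal P\oplus\mathcal Q$ as the polynomials
$$U(\Lambda,w)=\Lambda U_1+U_0(w),\qquad F(\Lambda,w)=\Lambda^2F_2+\Lambda F_1(w)+F_0(w).$$
Since $\nabla_{\p_x}\p_x=0$ and $Y$ is antisymmetric, the equations of motion have the form
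$$\dot\lambda=a_z(w),\quad a_z\in\mathcal Q;\qquad \dot w_j\in\lambda\mathcal P+\mathcal Q .$$
Convexity means that $a=a_0$ is positive on $S^{n-2}$. Consequently, along magnetic geodesics,
\begin{equation}\label{defD}
h\frac d{dt}\Big(e^{-x/h^2}U(\lambda/h,w)\Big)=e^{-x/h^2}(DU)(\lambda/h,w),
\end{equation}
where
\begin{equation}\label{D}
\begin{aligned}
(DU)_2&=(h^2\p_x-1)U_1,\\
(DU)_1&=(h^2\p_x-1)U_0+h(w\cdot e)U_1+h^2b\,U_0,\\
(DU)_0&=h(w\cdot e)U_0+a_zU_1+hb'U_0 .
\end{aligned}
\end{equation}
Here $b,b'$ are smooth matrix functions of $z$. At $z=0$, $h=0$ the symbol of $D\in\Psi^1$ is
$$dU=(\sigma\Lambda+i\eta\cdot w)U+a(w)U_1,\qquad \sigma=i\xi-1 .$$

Let $\vartheta\in C_c^\infty(-T,T)$ equal $1$ on $[-T/2,T/2]$. For $\chi\in C_c^\infty((-1,1)\times S^{n-2})$, define, with $\g=\g_{z,h\Lambda,\omega}$,
$$N_\chi F(z)=\int\chi(\Lambda,\omega)\vartheta(t)\,e^{(x-x(t))/h^2}F_{\g(t)}\big(\lambda(t)/h,w(t)\big)\,\frac{dt}h\,d\Lambda\,d\omega .$$

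\begin{Lemma}\label{symbol}
Near $0$, we have $N_\chi\in\Psi^{-1}$, and $N_\chi D$ is negligible. The symbol of $N_\chi$ is classical in $\zeta$ and depends smoothly on $z$ and $h\ge0$. At $z=0$, $h=0$ it equals
\begin{equation}\label{nchi}
n_\chi F=\int\chi\, e^{\sigma(\Lambda s+a(\omega)s^2/2)+is\eta\cdot\omega}F(\Lambda+a(\omega)s,\omega)\,ds\,d\Lambda\,d\omega,
\end{equation}
with homogeneous leading part $2\pi\int\chi F(\Lambda,\omega)\,\delta(\xi\Lambda+\eta\cdot\omega)\,d\Lambda\,d\omega$.
\end{Lemma}

\begin{proof}
Put $t=hs$. Then
$$X:=\frac{x(t)-x}{h^2}=\Lambda s+s^2A,\qquad Y':=\frac{y(t)-y}h=sW,$$
where $A\ge c$ and $W$ are smooth functions of $(z,h\Lambda,\omega,hs)$. The symbol is
$$\int\chi\,\vartheta(hs)\,e^{-X}e^{i(\xi X+\eta\cdot Y')}F\big(\lambda(t)/h,w(t)\big)\,ds\,d\Lambda\,d\omega .$$
The factor $e^{-X}$ has Gaussian decay in $s$. All derivatives of $X$, $Y'$ and the remaining amplitude, including those in $z$ and $h$, grow at most polynomially in $s$.

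Consider the Jacobian of $(\Lambda,s,\omega)\mapsto(X,Y')$, with the $\Lambda$ and $\omega$ columns divided by $s$. It has the block form
$$\begin{pmatrix}1+O(T)&O(1+|s|)\\ O(h)&J\end{pmatrix},$$
where $J$ is within $O(T+h+|z|)$ of an orthogonal matrix. As $h(1+|s|)\le h+T$, this matrix is invertible, with inverse polynomially bounded in $s$. So the phase has no critical points with $s\ne0$. Integration by parts shows that the region $|s|\ge1$ contributes a symbol of order $-\infty$, and that the region $|s|\ge T/2h$ contributes a negligible one.

Near $s=0$ the phase is $s\big(\xi(\Lambda+sA)+\eta\cdot W\big)$. At $s=0$, the second factor has nonzero differential in $(\Lambda,\omega)$ on its zero set when $\zeta\ne0$. Stationary phase, in $s$ and one variable transversal to this zero set, gives a classical symbol of order $-1$ with the stated leading part.

Finally, in $N_\chi DU$ we use \eqref{defD} and integrate by parts in $t$. The derivative falls on $\vartheta$, and $\vartheta'$ is supported where $|s|\ge T/2h$.
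\end{proof}

\subsection{Ellipticity modulo the gauge}
The symbols $\langle\zeta\rangle n_\chi$ and $\langle\zeta\rangle^{-1}d$ extend continuously to the radial compactification of $\R^n_\zeta$.

\begin{Lemma}\label{exact}
At every point of the compactification, $\langle\zeta\rangle^{-1}d$ is injective, and its range contains $\bigcap_\chi\ker\langle\zeta\rangle n_\chi$.
\end{Lemma}

\begin{proof}
Let $\zeta$ be finite. Since $\sigma\ne0$, the triangular form of \eqref{D} shows that $d$ is injective. It also shows that any $F$ can be reduced to $(0,0,F_0)$ by subtracting some $dU$. For $F=dU$ the integrand in \eqref{nchi} is an $s$-derivative, so $n_\chi d=0$. If $n_\chi(0,0,F_0)=0$ for all $\chi$, then
$$F_0(\omega)\int_\R e^{\sigma(\Lambda s+a(\omega)s^2/2)+is\eta\cdot\omega}\,ds=0$$
for all $\omega$ and $|\Lambda|<1$. A Gaussian integral is never zero, so $F_0=0$.

At infinity, take $|\zeta|=1$. The limit of $\langle\zeta\rangle^{-1}d$ is multiplication by $i(\xi\Lambda+\eta\cdot w)$, which is injective. An $F$ in the common kernel vanishes at all $(\Lambda,\omega)$ with $|\Lambda|<1$ and $\xi\Lambda+\eta\cdot\omega=0$.

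If $\xi\ne0$, we again reduce to $F=(0,0,F_0)$. Then $F_0$ vanishes on $\{\omega:|\eta\cdot\omega|<|\xi|\}$. Since $n\ge3$, this is a nonempty open subset of a connected sphere, so $F_0=0$.

If $\xi=0$, then $F_2=0$, and $F_1,F_0$ vanish on the unit sphere of $\eta^\perp$. Separating even and odd parts, we see that they vanish on $\eta^\perp$. So they are divisible by $\eta\cdot w$, and $F$ is in the range.
\end{proof}

\subsection{Proof of Proposition \ref{carleman}}
By Lemma \ref{exact} and compactness, there is a finite family $N=(N_{\chi_1},\dots,N_{\chi_m})$ such that $(\langle\zeta\rangle n_{\chi_j},\langle\zeta\rangle^{-1}d^*)$ is uniformly injective. Also $d^*d\ge c\langle\zeta\rangle^2$. Both bounds persist for $z\in B$ and small $h$, if $B$ is small.

Write $\equiv$ for equality modulo negligible operators on a neighborhood of $\overline{B_0}$. The parametrix construction gives $Q\in\Psi^{-2}$, $P\in\Psi^1$ and $P'\in\Psi^{-1}$, with kernels compactly supported in $B\times B$, such that
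$$D^*DQ\equiv1,\qquad PN+P'D^*\equiv1 .$$
Let $\Pi=1-DQD^*$. Then $D^*\Pi\equiv0$ and $N\Pi\equiv N$, so $\Pi\equiv PN$.

Apply this to $F_h=(0,0,e^{\tau x}F)$. With $U=QD^*F_h$ we obtain
$$F_h=DU+E,\qquad \|E\|_{n+2}\le C\|NF_h\|_{n+3,B}+O(h^\infty)\|F_h\|_n .$$
The first two components of $F_h$ vanish, and $(h^2\p_x-1)^{-1}$ has norm at most one on each Sobolev space. The first two lines of \eqref{D} therefore give, for small $h$,
$$\|U_1\|_{n+2}+\|U_0\|_{n+1}\le C\|E\|_{n+2}.$$
The third line gives $\|F_h\|_n\le C\|E\|_{n+2}$. Hence $\|F_h\|_n\le C\|NF_h\|_{n+3,B}$.

For small $B$, the cutoff $\vartheta$ equals $1$ whenever the geodesic is in $B_0$. Thus
$$N_\chi F_h(z)=h^{-1}e^{\tau x}\int\chi(\Lambda,\omega)\,IF(z,h\Lambda,\omega)\,d\Lambda\,d\omega .$$
The Sobolev embedding completes the proof. \qed

\section{Local uniqueness for the transport equation, $n=2$}

Take an isothermal coordinate $z$ centered at $p$, with $g=e^{2\sigma}|dz|^2$ and $\sigma(0)=0$. Write $\Omega=b\,e^{\sigma}dA$, where $dA$ is the Euclidean area form. Label unit vectors by their direction $\mu=e^{i\theta}$. Then
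\begin{equation}\label{X}
X:=e^\sigma G=\mu\p+\bar\mu\bar\p+a\p_\theta,\qquad a=i(\mu\p\sigma-\bar\mu\bar\p\sigma)+b .
\end{equation}
The flow $\phi_t$ of $X$ preserves $e^\sigma dA\,d\theta$. The function $a$ is the Euclidean curvature of the magnetic geodesics.

Expand $u=\sum u_k(z)\mu^k$. We write $u\in\cH_m$ if $u_k=0$ for $k<m$, and say that $u$ has \emph{degree} $\le m$ if $u_k=0$ for $|k|>m$. Functions in $\cH_0$ extend holomorphically to $|\mu|<1$. For $u\in\cH_0$ we have $Xu\in\cH_{-1}$ and
\begin{equation}\label{modes}
(Xu)_{-1}=\bar\p u_0,\qquad (Xu)_0=e^{-\sigma}\bar\p(e^\sigma u_1).
\end{equation}

\begin{Proposition}\label{transport}
Let $\p M$ be strictly magnetic convex at $p$, and let $O$ be a neighborhood of $p$ in the extended surface. There is a neighborhood $O'$ of $p$ with the following property. If $u\in C^\infty(SO)$ vanishes outside $M$ and $Xu\in\cH_{-1}$, then $u\in\cH_0$ over $O'$.
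\end{Proposition}

\subsection{Holomorphic first integrals}
Let $\Sigma_{z_0}$ be the union of the orbits that pass over $z_0$.

\begin{Lemma}\label{pencil}
For $z_0,z$ near $0$ there are real functions $h_{z_0}(z,\theta)$ and $c_{z_0}(z,\theta)$ of degree $\le1$, smooth in all variables, such that $\Sigma_{z_0}=\{h_{z_0}=0\}$ and
$$Xh_{z_0}=c_{z_0}h_{z_0},\qquad h_{z_0}=\im\big((z-z_0)\bar\mu\big)+O(|z-z_0|^2).$$
\end{Lemma}

\begin{proof}
Start with $h=\im((z-z_0)\bar\mu)$. Then $h$ and $Xh$ vanish over $z_0$. Suppose that $h$ has degree $\le1$ and that $X^jh$ vanishes over $z_0$ for $j<k$, where $k\ge2$. Then $X^kh(z_0,\cdot)$ is a real trigonometric polynomial of degree $\le k+1$.

Add to $h$ a term $B(z-z_0)+\re(\mu A(z-z_0))$, where $B$ is real, $A$ is complex, and both are homogeneous polynomials of degree $k$ on $\R^2$. Over $z_0$, this leaves $X^jh$ unchanged for $j<k$ and changes $X^kh$ by $k!\,(B(\mu)+\re(\mu A(\mu)))$. Every real trigonometric polynomial of degree $\le k+1$ has this form. By induction and Borel's lemma we find $h$ of degree $\le1$, smooth also in $z_0$, with $X^kh=0$ over $z_0$ for all $k$.

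Over $z\ne z_0$, the set $\Sigma_{z_0}$ consists of two nearly opposite directions $\theta_\pm$, which are smooth in polar coordinates around $z_0$. The values $e_\pm=h(z,\theta_\pm)$ vanish to infinite order at $z=z_0$. Hence
$$h_{z_0}=h-\frac{e_+\big(1-\cos(\theta-\theta_-)\big)+e_-\big(1-\cos(\theta-\theta_+)\big)}{1-\cos(\theta_+-\theta_-)}$$
is smooth and vanishes on $\Sigma_{z_0}$. For $z\ne z_0$ it is a nonzero trigonometric polynomial of degree one, so its zeros are exactly $\theta_\pm$ and they are simple.

Since $d_zh_{z_0}\ne0$ and $Xh_{z_0}$ vanishes on $\Sigma_{z_0}$, the quotient $c_{z_0}=Xh_{z_0}/h_{z_0}$ is smooth. It has degree $\le1$ because $Xh_{z_0}$ has degree $\le2$ and vanishes at $\theta_\pm$.
\end{proof}

Let $D_R=\{|z|<R\}$. We now dilate a small neighborhood of $0$ by a factor $1/\rho$, multiplying $h_{z_0}$ by $1/\rho$. We also cut off $\sigma$ and $b$ outside $D_4$. As $\rho\to0$, the functions $\sigma$, $b$, $a$, $c_{z_0}$ and $h_{z_0}-\im((z-z_0)\bar\mu)$ tend to zero in $C^\infty$ for $z_0,z\in D_4$. We fix $\rho$ small enough for the arguments below.

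The next lemma is a version with bounds of the integrating factors of \cite{SaU,PSU,Ai}.

\begin{Lemma}\label{factor}
There is a linear map sending each smooth $F$ of degree $\le1$ over $\overline{D_3}$ to a smooth $q\in\cH_0$ over $\overline{D_2}$, with $Xq=F$ and $\|q\|_{C^1}\le C\|F\|_{C^4}$. The constant is independent of small $\rho$.
\end{Lemma}

\begin{proof}
Solve $\p\varphi=F_1$ by a Cauchy transform and subtract $X\varphi$. It remains to treat $F=\bar\mu F_{-1}+F_0$, with a bound in terms of its $H^4$ norm. For such $F$ with compact support in $D_3$, put
$$u=\tfrac12\int_\R\sgn(-t)\,F\circ\phi_t\,dt,\qquad u^+=\sum_{k\ge0}u_k\mu^k .$$
Then $Xu=F$. Thus $SF:=Xu^+$ has only the modes $-1$ and $0$, and they are given by \eqref{modes}.

In the Euclidean case $u_0=\frac1{2\pi z}*F_{-1}$ and $u_1=\frac1{2\pi z}*F_0$, so $S=\frac12$. In general, for each sign of $t$, the base point of $\phi_t(z,\theta)$ is a smooth perturbation of polar coordinates around $z$. So the kernels of $F\mapsto u_0,u_1$ are $|z-z'|^{-1}$ times functions that are smooth in polar coordinates, and they converge to the Euclidean kernels as $\rho\to0$. Hence $S$ is a pseudodifferential operator of order zero which tends to $\frac12$.

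Let $\chi\in C_c^\infty(D_3)$ equal $1$ near $\overline{D_2}$. For small $\rho$, the operator $S'=1+\chi(2S-1)\chi$ is elliptic and uniformly invertible on $H^4$. The function $F'=2\chi S'^{-1}(\chi F)$ is smooth and satisfies $SF'=F$ over $\overline{D_2}$. Let $q$ be the function $u^+$ associated with $F'$. Then $\|q\|_{C^1}\le C\|F'\|_{C^2}\le C\|F\|_{H^4}$.
\end{proof}

Use the lemma to solve $Xq=-ia$ and $Xq_{z_0}=-c_{z_0}$. Both solutions are small in $C^1$, and $q_{z_0}$ is continuous in $z_0$. Define
\begin{equation}\label{P}
\Theta=\mu e^q\in\cH_1,\qquad P_{z_0}=\Theta\, h_{z_0}e^{q_{z_0}}\in\cH_0 .
\end{equation}
These are first integrals. Since $c_{z_0}$ is real, the factors in
\begin{equation}\label{factorization}
P_{z_0}=s_{z_0}\Xi_{z_0},\qquad s_{z_0}=h_{z_0}e^{\re q_{z_0}},\qquad \Xi_{z_0}=\Theta e^{i\im q_{z_0}},
\end{equation}
are first integrals too. The first is real and defines $\Sigma_{z_0}$. The second never vanishes and has winding number one on each fiber.

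\subsection{Proof of Proposition \ref{transport}}
We may assume that $D_4\subset O$, that $\p M$ is tangent to the real axis at $0$, and that $M$ lies on the upper side. For small $\rho$ the set $K=M\cap\overline{D_{3/2}}$ is connected and contains $i$. Let $\chi\in C_c^\infty(D_{3/2})$ equal $1$ on $D_1$, and put $F=\chi Xu\in\cH_{-1}$.

Let $\cG$ be the surface of orbits over $D_2$, and let $\cG_K$ be the compact set of those that meet $K$. We view first integrals as functions on $\cG$. With $IF=\int F\circ\phi_t\,dt$, Santal\'o's formula gives a smooth positive density $d\nu$ such that
\begin{equation}\label{santalo}
\int Fw\,e^\sigma dA\,d\theta=\int_\cG(IF)\,w\,d\nu
\end{equation}
for first integrals $w$.

\smallskip
\emph{Step 1: choices.} By \eqref{convex}, the two geodesics $\g_\pm$ tangent to $\p M$ at $0$ meet $M$ only at $0$. So they have an open neighborhood $\mathcal U\subset\cG$ of orbits that meet $M$ only in $D_1$. Along these orbits $F=Xu$, so $IF=0$ on $\mathcal U$. Thus $IF$ is supported in the compact set $E=\cG_K\setminus\mathcal U$. For the same reason,
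\begin{equation}\label{halves}
u=-\int_0^\infty F\circ\phi_t\,dt\ \text{ on }V_+,\qquad u=\int_{-\infty}^0F\circ\phi_t\,dt\ \text{ on }V_-,
\end{equation}
where $V_\pm$ is a neighborhood of $\{(0,\theta):\pm\sin\theta\le0\}$.

For small $z_0$ and $\delta>0$ put $z_1=z_0-\delta$. We abbreviate $h_j=h_{z_j}$, and similarly for $q,P,s,\Xi$. Note that $h_1(z_0,\theta)=-\delta\sin\theta+O(\delta^2)$. Choose a small disc $O'$ around $0$, then a point $z_*=-i\eta\in O'$ with $\eta>0$ small, and then $\delta$, so that the following hold.
\begin{itemize}
\item[(a)] For $z_0\in O'$, the two orbits passing over both $z_0$ and $z_1$ belong to $\mathcal U$.
\item[(b)] For $z_0\in O'$, we have $(z_0,\theta)\in V_\pm$ whenever $\pm h_1(z_0,\theta)>0$.
\item[(c)] For $z_0=z_*$, the two orbits in (a) miss $M$.
\end{itemize}
For (c), note that \eqref{convex} gives $r\le-c\eta+O(\eta^2)$ on the horizontal geodesics through $z_*$. These are the limits of the two orbits as $\delta\to0$. None of the choices depends on $u$.

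\smallskip
\emph{Step 2: moving the point into $M$.} For $z_0\in O'$ and $0<\epsilon\le1$, put
$$Q_{z_0,\epsilon}=P_0+i\epsilon P_1=\Xi_0\big(s_0+i\epsilon s_1e^{i\im(q_1-q_0)}\big).$$
Since the $q_j$ are small, this function on $\cG$ vanishes only where $s_0=s_1=0$. By (a), it has no zeros on $E$.

Let $\mathcal A$ be the closure in $C(E)$ of the continuous functions on $\cG_K$ that lie in $\cH_0$ over every point of $K$. It is a Banach algebra containing $1$, $\Theta$ and all $Q_{z_0,\epsilon}$. For such a continuous function $w$ we have $F\Theta^2w\in\cH_1$, so its fiber integrals vanish. By \eqref{santalo},
\begin{equation}\label{annihilate}
\int_E(IF)\,\Theta^2w\,d\nu=0\qquad\text{for all }w\in\mathcal A .
\end{equation}

We claim that every $Q_{z_0,\epsilon}$ is invertible in $\mathcal A$. By (c), $Q_{z_*,1}$ has no zeros over $K$, so its winding number is the same on all fibers over $K$. We compute it at $z=i$. Deforming $q_0$ and $q_1$ to zero, we see that it is $1$ plus the winding number of $h_0+ih_1$. The latter equals the winding number of $h_0+i(h_1-h_0)/\delta$, which is close to $\cos\theta-i\sin\theta$. The total is therefore zero. By the argument principle, $1/Q_{z_*,1}$ lies in $\cH_0$ over $K$, and hence in $\mathcal A$.

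The set of $(z_0,\epsilon)$ for which $Q_{z_0,\epsilon}$ is invertible in $\mathcal A$ is open. It is also closed, because $1/Q_{z_0,\epsilon}$ varies continuously in $C(E)$. The claim follows by connectedness. From \eqref{annihilate} we obtain
\begin{equation}\label{moments}
\int_\cG(IF)\,\frac{\Theta^k}{P_0+i\epsilon P_1}\,d\nu=0,\qquad k\ge2 .
\end{equation}

\smallskip
\emph{Step 3: the limit $\epsilon\to0$.} Fix $z_0\in O'$. On $E\cap\{s_0=0\}$ we have $ds_0\ne0$ and $s_1\ne0$. By the Sokhotski--Plemelj formula, near $E$,
$$\big(s_0+i\epsilon s_1e^{i\im(q_1-q_0)}\big)^{-1}\longrightarrow\mathrm{p.v.}\frac1{s_0}-i\pi\sgn(s_1)\,\delta(s_0)$$
as distributions. Pass to the limit in \eqref{moments} and lift the result by \eqref{santalo}. With $H=F\Theta^{k-1}e^{\sigma-q_0}\in\cH_0$, we get
\begin{equation}\label{limit}
\Big\langle\mathrm{p.v.}\frac1{h_0}-i\pi\sgn(h_1)\,\delta(h_0),\,H\Big\rangle=0,
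\end{equation}
where the pairing uses $dA\,d\theta$.

For $z\ne z_0$, the function $\mu h_0$ is a quadratic polynomial in $\mu$ with two simple roots on the unit circle. So $H\,d\theta/h_0=H\,d\mu/(i\mu h_0)$ is holomorphic in the open disc. Its principal value integral is $i\pi$ times the sum of the residues $H/\p_\theta h_0$ at the two roots. It follows that
$$\Big\langle\mathrm{p.v.}\frac1{h_0},H\Big\rangle=i\pi\big\langle\sgn(\p_\theta h_0)\,\delta(h_0),H\big\rangle .$$
There is no extra term from $z=z_0$. Indeed $d_zh_0\neq0$, so a smooth cutoff to $|z-z_0|<\epsilon'$ contributes $O(\epsilon')$ to either side.

Parametrize $\Sigma_{z_0}$ by $\phi_t(z_0,\theta)$. There $\p_\theta h_0=-t+O(t^2)$, and $\p_\theta h_0\ne0$ for $t\ne0$. So $\sgn\p_\theta h_0=-\sgn t$. The sign of $h_1$ is constant along orbits. The measure $\Theta^{k-1}e^{\sigma-q_0}\delta(h_0)\,dA\,d\theta$ is invariant under the flow. Evaluating it at $t=0$ shows that it equals $m_k(\theta)\,dt\,d\theta$, where $m_k=(\Theta^{k-1}e^{\sigma-q_0})(z_0,\cdot)$. Thus \eqref{limit} becomes
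$$\int m_k(\theta)\int_\R\big(-\sgn t-\sgn h_1(z_0,\theta)\big)\,F(\phi_t(z_0,\theta))\,dt\,d\theta=0 .$$
By (b) and \eqref{halves}, the inner integral is $2u(z_0,\theta)$. Hence $\int u(z_0,\theta)\,m_k\,d\theta=0$ for all $k\ge2$.

The function $\Theta(z_0,\cdot)$ is $C^1$-close to $\mu$, so it maps the closed unit disc conformally onto a closed Jordan domain. By Mergelyan's theorem, polynomials in $\Theta(z_0,\cdot)$ are dense in the disc algebra. Also $m_2/\mu$ is invertible in that algebra. So each $\mu^j$ with $j\ge1$ is a uniform limit of linear combinations of the $m_k$. Therefore $u_{-j}(z_0)=0$ for all $j\ge1$. \qed

\section{Proofs of the rigidity theorems}

\subsection{Proof of Theorem \ref{local} for $n\ge3$}
Normalize the systems by Lemma \ref{jets}. The Riemannian geodesics normal to the hypersurface $H$ of Section 3 agree for the two metrics until they enter $M$, which they do transversally. We identify the two sets of normal coordinates and subtract $d\int_0^x\alpha(\p_x)\,dx$ from $\alpha$, and likewise for $\tilde\alpha$. This preserves the conclusions of Lemma \ref{jets}. Now the function $F$ in \eqref{defF} takes values in $\mathcal Q$.

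Take $T,B,B_0$ as in Proposition \ref{carleman}, so small that \eqref{parabola} holds for $z\in3B$. Let $F'=\varphi F$, where $\varphi\in C_c^\infty(B_0)$ equals $1$ near $p$. Set
$$A(\tau)=\sup e^{\tau x}|F'|,\qquad m(s)=\sup_{x\ge s}|F'|\le e^{-\tau s}A(\tau).$$
Since $F'$ is smooth and vanishes for $x\ge0$, we have $A(\tau)=O(\tau^{-\infty})$.

Choose $0<\delta<cT^2/2$ so that $M\cap\{x\ge-2\delta\}$ lies in the interior of $\{\varphi=1\}$ and the replacement property holds for its chords. Let $\tau$ be large, $|\lambda|\le\tau^{-1/2}$ and $x\ge-\delta$. By \eqref{parabola}, the segment $\g_{z,\lambda,\omega}$ stays above the level $x-C/\tau\ge-2\delta$ and has its ends outside $M$. So Lemma \ref{quadratic} applies, and $F'=F$ near the segment.

We use the standard interpolation inequality $\|f\|_{C^j}\le C\|f\|_\infty^\theta$, with $\theta=\sqrt3/2$. It holds on half-spaces and on cubes of fixed size, with $C$ depending on bounds for higher derivatives of $f$. Applied to $F'$ on half-spaces, it gives
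$$|IF'(z,\lambda,\omega)|\le C\,m(x-C/\tau)^{2\theta}.$$
For $z\in B$, apply it again to $IF'(\cdot,\lambda,\omega)$ on a cube which has a vertex at $z$ and lies above the level $x$. For $|\nu|\le k$ we get
$$|\p_z^\nu IF'(z,\lambda,\omega)|\le C\,m(x-C/\tau)^{3/2}\le Ce^{-\tau x}A(2\tau/3)^{3/2}.$$
For $x<-\delta$ we use only that these derivatives are bounded. Proposition \ref{carleman} yields
\begin{equation}\label{recursion}
A(\tau)\le C\tau^k\big(A(2\tau/3)^{3/2}+e^{-\delta\tau}\big).
\end{equation}

Let $\tau_j=(3/2)^j\tau_0$ and $b_j=C_1\tau_j^{2k}\big(A(\tau_j)+e^{-\delta\tau_j}\big)$. By \eqref{recursion}, $b_{j+1}\le C'C_1^{-1/2}b_j^{3/2}$, with $C'$ independent of $C_1$ and $\tau_0$. Fix $C_1\ge\max(1,C'^2)$. Since $A(\tau)=O(\tau^{-\infty})$, we can then fix a large $\tau_0$ with $b_0\le e^{-1}$. It follows that
$$A(\tau_j)\le b_j\le e^{-(3/2)^j}=e^{-\tau_j/\tau_0}.$$
Letting $j\to\infty$ gives $F'=0$ for $x>-1/\tau_0$. Hence $g=\tg$ and $\alpha=\tilde\alpha$ near $p$. \qed

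\subsection{Proof of Theorem \ref{local} for $n=2$}
Normalize the systems by Lemma \ref{jets}. Let $w\in\cH_0$ be a first integral of the first system over $D_2$, and let $\tilde w=w\circ\kappa$. Let $u$ be the sum of the negative Fourier modes of $\tilde w$ with respect to $\tg$. It vanishes outside $M$, and $\tilde Gu=-\tilde G(\tilde w-u)\in\cH_{-1}$. By Proposition \ref{transport}, $u=0$ near $p$. Thus $\tilde w\in\cH_0$ over a connected neighborhood $O'$ of $p$ which does not depend on $w$.

First let $w$ be the function \eqref{P} with $z_0=0$. By \eqref{modes}, its zeroth mode $w_0$ is $g$-holomorphic, and by Lemma \ref{pencil} it has a simple zero at $p$. Likewise $\tilde w_0$ is $\tg$-holomorphic, and $\tilde w_0=w_0$ outside $M$. So $w_0^{-1}\circ\tilde w_0$ is a local diffeomorphism, conformal from $\tg$ to $g$ and equal to the identity outside $M$. Pushing the second system forward, we may assume that $\tg=e^{2\tilde\sigma}|dz|^2$ with $\tilde\sigma=\sigma$ outside $M$. The preceding paragraph applies to this new system.

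Now let $w=P_{z_0}$ with $z_0\in O'$. By \eqref{modes}, $\tilde w_0$ and $e^{\tilde\sigma}\tilde w_1$ are holomorphic in $z$. They agree with $w_0$ and $e^\sigma w_1$ outside $M$, hence on $O'$. Since $w$ vanishes over $z_0$, we get $\tilde w(z_0,\mu)=O(\mu^2)$ at $\mu=0$.

By \eqref{factorization}, $\tilde w=\tilde s\,\tilde\Xi$, where $\tilde s=s_{z_0}\circ\kappa$ is real and $\tilde\Xi=\Xi_{z_0}\circ\kappa$ has no zeros. The winding number of $\tilde\Xi$ is one over points outside $M$, hence over all of $O'$. So $\tilde\Xi(z_0,\cdot)=\mu e^\vartheta$ with $\vartheta$ smooth on the circle. Choose $\varphi$ holomorphic in the unit disc, and smooth up to the circle, with $\im\varphi=\im\vartheta$ on the circle. The function $\mu^{-1}e^{-\varphi}\tilde w(z_0,\mu)$ is holomorphic in the disc, real on the circle and zero at $\mu=0$. It therefore vanishes identically, and $\tilde s=0$ over $z_0$.

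This says that for every $v$ over $O'$, the geodesic $\kappa(v)$ passes through the base point of $v$. Since $\kappa$ is locally constant along orbits, each magnetic geodesic of the second system is locally a magnetic geodesic of the first, as a set. The orientations agree outside $M$, hence everywhere by continuity. So the Euclidean curvatures agree: $\tilde a=a$. Comparing modes in \eqref{X} gives $d\tilde\sigma=d\sigma$ and $\tilde b=b$. As $\tilde\sigma=\sigma$ outside $M$, the two systems coincide near $p$. \qed

\subsection{Local consequences}

\begin{proof}[Proof of Corollary \ref{action}]
As $s\to0+$, $\mathbb A(y,y+s\omega)/s$ tends to $|\omega|_g-\alpha(\omega)$. The even and odd parts of this limit determine $\iota^*g$ and $\iota^*\alpha$. Then \eqref{variation} determines the tangential end velocities of every chord. So $L=\tilde L$ near $S_p\p M$, and Theorem \ref{local} applies.
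\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
We may assume that $f$ is real. If $f=r^kf_k(y)+O(r^{k+1})$, integration over chords shrinking to $y$ gives $f_k(y)=0$. So $f$ extends smoothly by zero near $p$. With $V_\pm$ as in the proof of Lemma \ref{transfer}, let $u$ be minus the integral of $f$ over the time interval $[0,T]$ on $V_+$, and its integral over $[-T,0]$ on $V_-$. By hypothesis the definitions agree, and $u=0$ outside $M$. Moreover $Gu=f$. By Proposition \ref{transport}, $u\in\cH_0$ near $p$. Being real, $u$ is independent of $\theta$. Then $f=Gu$ has zero mean on each fiber, so $f=0$.
\end{proof}

\begin{Remark}\label{conformal}
If $\tg$ is conformal to $g$, then $\psi^*g=e^{2\varphi}g$ for some $\varphi$. For $n=2$, $\psi$ is holomorphic and fixes an arc, so it is the identity. For $n\ge3$, we have $\varphi=0$ on $\p M$, and comparing second fundamental forms gives $d\varphi=0$ there. Hence $\psi$ has the $2$-jet of the identity at $p$. A conformal map in dimension at least three is determined by its $2$-jet at a point \cite{Ko}, so again $\psi$ is the identity.
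\end{Remark}

\subsection{Proof of Theorem \ref{global}}
We use layer stripping, as in \cite{SUV21,Zh1}. Extend the second system to a closed manifold containing $\tilde M$. Put $M_t=\{f>t\}$ for $t\ge a$.

If $v$ is based outside $Z$ and $df(v)\ge0$, then $f$ increases strictly along the forward magnetic geodesic of $v$. This geodesic reaches $\p M$, since otherwise its limit set would contain an orbit in a level set outside $Z$. The same holds backward if $df(v)\le0$.

Call a map from an open subset of $M$ to $\tilde M$ \emph{admissible} if it pulls $(\tg,\tO)$ back to $(g,\Omega)$, fixes boundary points, and sends interior points to interior points. We do not require injectivity. By Theorem \ref{local}, boundary normal coordinates define an admissible map $\psi_0$ on a collar $\mathcal C=\{r<r_0\}$, in which we may assume \eqref{convex}.

An admissible map on $M_t$ is unique, because each point is joined to $\p M$ by a magnetic geodesic in $M_t$. It agrees with $\psi_0$ on $M_t\cap\mathcal C$. Indeed, take a geodesic through a point of this set, tangent to the level set of $f$. One of its two halves stays in $M_t\cap\mathcal C$ until it reaches $\p M$.

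Let $t\ge a$ be the infimum of the levels for which an admissible map exists. By uniqueness there is an admissible $\psi$ on $M_t$. Suppose that $t>a$, and let $q$ be an interior point with $f(q)=t$. Take $z\in M_t$ close to $q$ on the normal to the level set. At the points of $M_t$ near $q$ we have
$$\psi=\widetilde{\exp}_{\psi(z)}\circ d\psi_z\circ\exp_z^{-1}.$$
This extends $\psi$ to a local diffeomorphism near $q$. The point $\psi(q)$ is interior. Otherwise the image of a magnetic geodesic tangent to the level set at $q$ would touch $\p\tilde M$ from inside, contradicting strict convexity.

Near $q$, compare $(g,\Omega)$ and $\psi^*(\tg,\tO)$ on the domain $\{f\le t\}$. They agree on $\{f\ge t\}$, so its boundary is strictly magnetic convex for both. Let $v$ be a nearly tangent inward vector, and let $v',v''$ be its exit vectors for the two systems. The backward orbit of $v$ and the forward orbits of $v',v''$ for the first system run in $M_t$ until they reach $\p M$, say at $v_0,v_1',v_1''$. Then $L(v_0)=v_1'$, and applying $\psi$ shows that $\tilde L(v_0)=v_1''$. Hence $v_1'=v_1''$, and so $v'=v''$.

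By Theorem \ref{local}, the map defined by the normal exponential maps of the level set and its image is admissible near $q$. It agrees with $\psi$ on $M_t$, and with $\psi_0$ near points of the level set in $\mathcal C$. By compactness, $\psi$ extends admissibly to a neighborhood of $\{f\ge t\}$. This contradicts the choice of $t$. Thus $\psi$ is defined on $M\setminus Z$.

It remains to cross $Z$. Let $z\notin Z$ be an interior point. We claim that, for short interior segments,
\begin{equation}\label{cross}
\psi(\g_{z,v}(s))=\tilde\g_{\psi(z),d\psi(v)}(s)\qquad\text{whenever }\g_{z,v}(s)\notin Z .
\end{equation}
This is clear if the segment avoids $Z$. In case (i) almost every direction $v$ gives such a segment, and the claim follows by continuity.

In case (ii), suppose that the segment meets $Z$. Then $f$ is decreasing at its start and increasing at its end. So it extends to a geodesic from $\p M$ to $\p M$, and the two added pieces avoid $Z$. Since $L=\tilde L$, their images are the initial and final pieces of a single geodesic in $\tilde M$. Since $\ell=\tilde\ell$, this geodesic has the same length as the original one. This proves \eqref{cross}.

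The set $M\setminus Z$ is dense. Given an interior point of $Z$, choose $z\notin Z$ close to it. Then \eqref{cross} extends $\psi$ smoothly across that point. Near $\p M$ we use $\psi_0$. By density, the extension takes values in $\tilde M$ and pulls $(\tg,\tO)$ back to $(g,\Omega)$. It is a local diffeomorphism, so it sends interior points to interior points. Hence $\psi:M\to\tilde M$ is a covering map. Each boundary point has exactly one preimage, so $\psi$ is a diffeomorphism. \qed

\end{document}
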